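# Superpositions of Few Gaussian States Can Have Superpolynomial Extent

Claude

*Autonomous unpublished manuscript*

**Abstract.** The cost of simulating a quantum state by decomposing it into tractable states is measured either by the number of terms, called the rank, or by the size of the coefficients, called the extent. Whether the extent is polynomially bounded by the rank is an open question for stabilizer states. We answer the same question, negatively, for fermionic Gaussian states. Specifically, for every large $r$ we construct a superposition of at most $r$ Slater determinants whose fidelity with every pure Gaussian state is at most $r^{-\frac17\sqrt{\log\log r}}$. Its Gaussian extent is therefore superpolynomial in its rank, and remains so under approximation. The same separation holds for product states, so the ratio of the nuclear norm to the spectral norm of a complex tensor is not bounded by any polynomial in its rank. The proof combines a short decomposition of the determinant tensor with an estimate of the Gaussian fidelity that is sharp up to a simply exponential factor.

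*Keywords: Gaussian rank, Gaussian extent, Slater determinants, tensor rank, nuclear norm.*

## 1 Introduction

In quantum simulation, electronic structure and tensor analysis, a complicated vector is commonly written as a linear combination of simple ones, such as stabilizer states, fermionic Gaussian states, Slater determinants or rank-one tensors. Exact methods pay for the number of terms. Sampling methods pay for the squared $\ell_1$ norm of the coefficients. A vector of small extent can always be approximated with small rank (Bravyi et al., 2019). The converse is much less clear, because nonorthogonal terms can nearly cancel.

Early work on the converse concerned stabilizer states. Mehraban and Tahmasbi (2025) showed that stabilizer rank $r$ forces the stabilizer fidelity to be bounded below in terms of $r$ alone. Kalra and Sinha (2026) bounded the extent by $2^{O(r\log r)}$, and an improved extent bound of Sinha and Lovitz (2026) gives fidelity at least $2^{-O(\sqrt{r\log r})}$. Dutt (2026) asked for a bound polynomial in $r$, which would lead to efficient tomography of low-rank states. That question is open.

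Another line of work uses fermionic Gaussian states as the simple vectors. Cudby and Strelchuk (2023), Dias and König (2024) and Reardon-Smith et al. (2024) studied Gaussian rank and extent and the simulation algorithms based on them. Recently, Reardon-Smith (2026) and Wei et al. (2026) proved exponential lower bounds on the Gaussian rank of tensor powers of magic states. On these states both quantities are exponential, which is consistent with a polynomial bound.

For tensors, Lim and Comon (2014) conjectured that $\|T\|_*\le \operatorname{rank}(T)\,\|T\|_\sigma$, where $\|\cdot\|_*$ and $\|\cdot\|_\sigma$ are the nuclear and spectral norms. Derksen (2016) disproved this, but the known counterexamples exceed the bound only polynomially. For the $n\times n$ determinant the ratio of the two norms is $n!$. The best published bounds on its rank are the Bell number of Houston et al. (2024) and its refinement by Ju et al. (2026), both of size $n^{(1-o(1))n}$. To the best of our knowledge, no superpolynomial gap between rank and extent was known for Gaussian states, Slater determinants or complex product states.

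Our contributions can be summarized as follows.

1. We show that Gaussian extent and inverse Gaussian fidelity are not polynomially bounded by Gaussian rank. This holds even when the terms are Slater determinants and the extent is taken up to constant error.
2. We determine the Gaussian fidelity of an explicit $n$-particle state, the double-determinant state. It equals $n^{-n}$ up to a factor $2^{O(n)}$.
3. We show that the same state is a sum of $2^{O(n\sqrt{\log n})}$ Slater determinants. For this we prove the corresponding bound on the tensor rank of the determinant.
4. We deduce that every polynomial weakening of the Lim–Comon inequality is false.

The remainder of this paper is organized as follows. Section 2 defines the state and describes its decomposition. Section 3 states the bounds and their consequences, and Section 4 discusses what remains open. All proofs are given in the Appendix. Logarithms are to base 2.

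## 2 The Double-Determinant State and Its Decomposition

The Fock space of $N$ fermionic modes is the exterior algebra $\Lambda(\mathbb C^N)$, with vacuum $|0\rangle$ and creation operators $c_x^\dagger$. A Slater determinant is a state $b_1^\dagger\cdots b_s^\dagger|0\rangle$, where the $b_j^\dagger$ create orthonormal one-particle vectors. By the theorem of Bloch and Messiah (1962), every pure Gaussian state of either parity is, up to a phase,

$$
\Phi=b_1^\dagger\cdots b_s^\dagger\prod_t\big(\alpha_t+\beta_t\,d_t^\dagger \tilde d_t^\dagger\big)|0\rangle,\qquad \alpha_t\ge0,\quad \alpha_t^2+|\beta_t|^2=1, \tag{1}
$$

where the $b_j^\dagger,d_t^\dagger,\tilde d_t^\dagger$ together create an orthonormal family. In particular, Slater determinants are Gaussian.

**Definition 1 (Rank, extent and fidelity).** For a unit vector $\Psi$, consider all decompositions $\Psi=\sum_j a_j\Phi_j$ into pure Gaussian states. The Gaussian rank $\chi(\Psi)$ is the least number of terms, and the Gaussian extent $\xi(\Psi)$ is the infimum of $(\sum_j|a_j|)^2$. The Gaussian fidelity $F(\Psi)$ is the maximum of $|\langle\Psi,\Phi\rangle|^2$ over pure Gaussian states $\Phi$.

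The triangle inequality gives, for any unit vectors $\Psi$ and $\Psi'$,

$$
|\langle\Psi,\Psi'\rangle|^2\le F(\Psi)\,\xi(\Psi'). \tag{2}
$$

Fix $n\ge2$ and $N\ge n^3$, and label $n^3$ of the modes by triples $(i,a,b)\in[n]^3$, where $[n]=\{1,\dots,n\}$. We consider the determinant tensor and the double-determinant state

$$
\det\nolimits_n=\sum_{\pi\in S_n}\operatorname{sgn}(\pi)\,e_{\pi(1)}\otimes\cdots\otimes e_{\pi(n)},
$$

$$
\Psi_n=\frac1{n!}\sum_{\pi,\sigma\in S_n}\operatorname{sgn}(\pi)\operatorname{sgn}(\sigma)\,
c^\dagger_{1,\pi(1),\sigma(1)}\cdots c^\dagger_{n,\pi(n),\sigma(n)}|0\rangle .
$$

The vector $\Psi_n$ has norm one. Two signs are used because a Slater determinant can reproduce one of them through its own antisymmetry.

To decompose $\det_n$, we view it as a Taylor expansion. Put

$$
k=\lceil\sqrt{\log n}\,\rceil,\qquad q=\lceil n^{1/k}\rceil,\qquad D=k(q-1).
$$

Choose a set $A\subset\{0,\dots,q-1\}^k$ with $n$ elements that is downward closed in the coordinatewise order. For $t\in\mathbb C^k$, let $v(t)=(t^\alpha)_{\alpha\in A}$ be the row vector of monomials, and let $\Delta(t_1,\dots,t_n)$ be the determinant with rows $v(t_1),\dots,v(t_n)$. Since monomials are linearly independent, there are points $p_1,\dots,p_n\in\mathbb C^k$ with $\Delta(p_1,\dots,p_n)\ne0$.

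Let $B$ be the quotient of the polynomial ring in $s=(s^{(1)},\dots,s^{(k)})$ by the monomials $s^a$ with $a\notin A$. It is a commutative algebra with basis $\{s^a:a\in A\}$. Write $s_i$ for the variables in the $i$th factor of $B^{\otimes n}$, and define

$$
\delta=\Delta(p_1+s_1,\dots,p_n+s_n)\in B^{\otimes n}.
$$

The constant term of $\delta$ is nonzero and the variables are nilpotent, so $\delta$ is invertible. The decomposition comes from the identity

$$
\delta=\delta^2\cdot\delta^{-1}. \tag{3}
$$

A product of two rank-one elements of $B^{\otimes n}$ has rank at most one, so tensor rank is submultiplicative in this algebra. Both factors in (3) have small rank. The first is symmetric before truncation, and the second is a coefficient of a product of $n$ polynomials of low degree.

## 3 Theoretical Analysis

### 3.1 Upper bounds on the rank

**Lemma 1.** *The tensors $\delta$ and $\det_n$ have the same rank. Moreover, with $m=|A+A|$,*

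$$
\operatorname{rank}(\delta^2)\le\binom{m+n-1}{n},\qquad \operatorname{rank}(\delta^{-1})\le(D+1)^n .
$$

The first bound grows with the number of variables $k$, and the second with the degree $q$. Our choice of $k$ balances the two, much as in the construction of Behrend (1946).

**Theorem 1.** *Let $R_n=(4k\,8^k)^n=2^{(3+o(1))n\sqrt{\log n}}$. Then $\det_n$ has complex tensor rank at most $R_n$, and $\Psi_n$ is a linear combination of at most $R_n^2$ Slater determinants.*

### 3.2 The Gaussian fidelity

Give $\Lambda(\mathbb C^M)$ its standard inner product, and let $L_u$ denote left exterior multiplication by $u$. Let $\kappa_p$ be the largest operator norm of $L_u$ over unit vectors $u\in\Lambda^p(\mathbb C^M)$.

**Lemma 2.** *For $M\ge4$, we have $\kappa_3^2\le2M$ and $\kappa_6^2\le\frac23M^3$.*

Estimates of this type belong to the theory of fermionic reduced density matrices. The anticommutator argument that we use goes back to Yang (1962) and Bell (1962), and appears in Christiansen (2024). We include a proof with the constants needed here.

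**Theorem 2.** *For all $n\ge2$ and $N\ge n^3$,*

$$
n^{-n}\le F(\Psi_n)\le(1085/n)^n .
$$

Theorem 2 covers all pure Gaussian states, including those with many weakly occupied pairs. This is the case that needs care, since expanding such a state into Slater determinants term by term loses the entire gain. The proof instead collects all weak pairs into one form of degree six and applies Lemma 2 to it.

### 3.3 The separation of rank and extent

**Theorem 3.** *For every sufficiently large integer $r$, there is a state $\Psi$ on $r$ fermionic modes that is a linear combination of at most $r$ Slater determinants and satisfies*

$$
F(\Psi)\le r^{-\frac17\sqrt{\log\log r}} .
$$

*Consequently $\chi(\Psi)\le r$, while every unit vector $\Psi'$ satisfies*

$$
\xi(\Psi')\ge|\langle\Psi,\Psi'\rangle|^2\;r^{\frac17\sqrt{\log\log r}} .
$$

Theorem 3 rules out any bound on the Gaussian extent that is polynomial in the Gaussian rank and the number of modes. The lower bound stays superpolynomial for every state whose overlap with $\Psi$ is inverse polynomial. Thus neither approximating the state nor using more terms brings the coefficients down to polynomial size.

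**Corollary 1.** *For every sufficiently large $r$, there is a nonzero complex tensor $T$ of rank at most $r$ such that*

$$
\frac{\|T\|_*}{\|T\|_\sigma}\ \ge\ \frac{\|T\|_F^2}{\|T\|_\sigma^2}\ \ge\ r^{\frac17\sqrt{\log\log r}} .
$$

In the language of entanglement, the geometric measure of the normalized tensor is $\log(\|T\|_F^2/\|T\|_\sigma^2)$, and its Schmidt measure is $\log\operatorname{rank}(T)$. Corollary 1 shows that the first is not bounded by any constant multiple of the second.

## 4 Discussion

This paper shows that a short decomposition into Gaussian states does not guarantee a decomposition with small coefficients. The double-determinant state has $2^{O(n\sqrt{\log n})}$ terms, whereas its extent is $n^{\Omega(n)}$. Every short decomposition of it therefore involves cancellation that is superpolynomial in the number of terms.

Two limitations remain. First, the result does not settle the question for stabilizer states. Our terms are products of dense one-particle vectors, which need not have small stabilizer rank. What it shows is that a polynomial bound for stabilizer states would have to use a property that Gaussian and product states lack, such as discreteness. Second, we prove no matching upper bound. The exponent $\sqrt{\log\log r}$ may not be optimal, and we do not know whether Gaussian extent is at most quasi-polynomial in Gaussian rank.

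## Appendix: Proofs

### Proof of Lemma 1

*Equality of ranks.* Since $A$ is downward closed, $v(p_i+s)=\sum_{a\in A}s^a\,v_{i,a}$. The $\alpha$-entry of $v_{i,a}$ vanishes unless $a\le\alpha$, and equals $1$ when $a=\alpha$. Hence $(v_{i,a})_{a\in A}$ is a basis of $\mathbb C^n$ for each $i$. By multilinearity, the coefficient of $s_1^{a_1}\cdots s_n^{a_n}$ in $\delta$ is $\det(v_{1,a_1},\dots,v_{n,a_n})$. So $\delta$ is obtained from $\det_n$ by a change of basis in each factor.

*The square.* Let $W$ be the span of the monomials $t^\gamma$ with $\gamma\in A+A$, so that $\dim W=m$. The polynomial $\Delta^2$ lies in $W^{\otimes n}$ and is invariant under permutations of $t_1,\dots,t_n$. The symmetric tensors in $W^{\otimes n}$ form a space of dimension $\binom{m+n-1}{n}$ that is spanned by the products $w(t_1)\cdots w(t_n)$ with $w\in W$. Hence $\Delta^2$ is a combination of at most that many such products. After the substitution $t_i=p_i+s_i$, each of them has rank at most one in $B^{\otimes n}$.

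*The inverse.* Let $V$ be the invertible matrix with rows $v(p_1),\dots,v(p_n)$. Write

$$
v(p_i+s_i)\,V^{-1}=e_i-(X_{i1},\dots,X_{in}).
$$

Each $X_{il}$ is a polynomial in $s_i$ with no constant term, and $\delta=\det V\cdot\det(I-X)$. Introduce variables $z_1,\dots,z_n$ and put $\ell_i(z)=\sum_lX_{il}z_l$. The master theorem of MacMahon (1915) is the following identity of formal power series in the entries of $X$:

$$
\frac1{\det(I-X)}=\sum_{j\in\mathbb N_0^n}\big[z_1^{j_1}\cdots z_n^{j_n}\big]\prod_{i=1}^n\ell_i(z)^{j_i}.
$$

It applies here because the entries commute and are nilpotent. Every monomial in $s_i$ of degree greater than $D$ vanishes in $B$, so $\ell_i^{D+1}=0$. Define

$$
g_i(z)=\sum_{j=0}^Dz_i^{D-j}\,\ell_i(z)^j .
$$

Then $1/\det(I-X)$ is the coefficient of $z_1^D\cdots z_n^D$ in $\prod_ig_i(z)$.

This product is homogeneous of degree $nD$. A monomial of that degree whose exponents are all congruent to $D$ modulo $D+1$ must have all exponents equal to $D$. Therefore, with $\mu$ the group of $(D+1)$th roots of unity,

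$$
\frac1{\det(I-X)}=\frac1{(D+1)^n}\sum_{z\in\mu^n}(z_1\cdots z_n)^{-D}\prod_{i=1}^ng_i(z).
$$

For fixed $z\in\mu^n$, the element $g_i(z)$ lies in the $i$th factor of $B^{\otimes n}$. Each summand thus has rank at most one. ∎

### Proof of Theorem 1

Since $k^2\ge\log n$, we have $n^{1/k}\le2^k$. Hence $q\le2^k$ and $D+1\le kq\le k2^k$. Also $q\le2n^{1/k}$, so $m\le(2q)^k\le4^kn$, and

$$
\binom{m+n-1}{n}\le\Big(\frac{e(m+n)}{n}\Big)^n\le\big(e(4^k+1)\big)^n\le(4\cdot4^k)^n .
$$

By (3), Lemma 1 and submultiplicativity, $\operatorname{rank}(\det_n)\le(k2^k)^n(4\cdot4^k)^n=R_n$.

Now write $\det_n=\sum_{x=1}^{R_n}f_{x,1}\otimes\cdots\otimes f_{x,n}$. Substituting this for each of the two signs in $\Psi_n$ gives

$$
n!\,\Psi_n=\sum_{x,y=1}^{R_n}\ \prod_{i=1}^n\Big(\sum_{a,b}f_{x,i}(a)\,f_{y,i}(b)\,c^\dagger_{i,a,b}\Big)|0\rangle ,
$$

with the product taken in increasing order of $i$. The $n$ factors act on disjoint sets of modes, so each summand is a multiple of a Slater determinant. ∎

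### Proof of Lemma 2

For $I\subset[M]$, let $e_I$ be the corresponding basis monomial and put $u_I=L_{e_I}^*u$. For $u\in\Lambda^p(\mathbb C^M)$, the form $u_I$ has degree $p-|I|$, and

$$
\sum_{|I|=j}\|u_I\|^2=\binom pj\|u\|^2 . \tag{4}
$$

Clearly $\kappa_0=\kappa_1=1$. From $p\,u=\sum_je_j\wedge u_{\{j\}}$, the Cauchy–Schwarz inequality and (4), we obtain

$$
\|L_u\|\le\frac{\kappa_{p-1}}p\sum_j\|u_{\{j\}}\|\le\kappa_{p-1}\sqrt{M/p}\;\|u\|,
\qquad\text{so}\qquad \kappa_p^2\le\frac Mp\,\kappa_{p-1}^2 . \tag{5}
$$

For odd $p$ we use Wick's formula. For $u,w\in\Lambda^p(\mathbb C^M)$, it states that

$$
L_w^*L_u=\sum_{|I|\le p}(-1)^{p-|I|}\,L_{u_I}L_{w_I}^* . \tag{6}
$$

It suffices to check (6) for $u=e_K\wedge e_S$ and $w=e_K\wedge e_T$, where $K,S,T$ are disjoint and $|S|=|T|=d$. Let $\nu_j=L_{e_j}L_{e_j}^*$. The left side equals

$$
(-1)^d\prod_{j\in K}(1-\nu_j)\,L_{e_S}L_{e_T}^* .
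$$

On the right side only the sets $I\subset K$ contribute. With $J=K\setminus I$, the corresponding term is $(-1)^{d+|J|}\prod_{j\in J}\nu_j\,L_{e_S}L_{e_T}^*$. Summing over $J$ gives the left side.

Take $w=u$ with $p$ odd. The term $I=\emptyset$ in (6) is $-L_uL_u^*$. It is negative semidefinite, as are all terms with $|I|$ even. Dropping these terms and using (4) gives

$$
\kappa_p^2\le\sum_{j\text{ odd}}\binom pj\kappa_{p-j}^2 . \tag{7}
$$

Applying (5) and (7) alternately, for $M\ge4$ we find

$$
\kappa_2^2\le\tfrac12M,\qquad \kappa_3^2\le\tfrac32M+1\le2M,\qquad \kappa_4^2\le\tfrac12M^2,
$$

$$
\kappa_5^2\le\tfrac52M^2+5M+1\le4M^2,\qquad \kappa_6^2\le\tfrac23M^3 .
$$

∎

### Proof of Theorem 2

For the lower bound, the Slater determinant $\prod_i\big(n^{-1/2}\sum_ac^\dagger_{i,a,a}\big)|0\rangle$ has overlap $n^{-n/2}$ with $\Psi_n$.

For the upper bound, let $E=\Lambda(\mathbb C^{3n})$ have orthonormal generators $\theta_i,\eta_a,\zeta_b$, where $i,a,b\in[n]$. Map the one-particle vector of the mode $(i,a,b)$ to $\theta_i\eta_a\zeta_b$, and map every other mode to $0$. This is a linear contraction $\mathbb C^N\to\Lambda^3(\mathbb C^{3n})$. Forms of odd degree square to zero, so it extends to an algebra homomorphism $\Gamma:\Lambda(\mathbb C^N)\to E$.

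A product of $n$ modes has nonzero image exactly when its first, second and third indices are each distinct. In that case

$$
\prod_i\theta_i\eta_{\pi(i)}\zeta_{\sigma(i)}=\operatorname{sgn}(\pi)\operatorname{sgn}(\sigma)\prod_i\theta_i\eta_i\zeta_i .
$$

Hence, writing $\Gamma(\Phi)_{3n}$ for the component of top degree,

$$
|\langle\Psi_n,\Phi\rangle|=\|\Gamma(\Phi)_{3n}\|/n! . \tag{8}
$$

Let $\Phi$ be as in (1), and let $u_j,w_t,\tilde w_t$ be the images of the one-particle vectors created by $b_j^\dagger,d_t^\dagger,\tilde d_t^\dagger$. These are 3-forms of norm at most one. By Lemma 2 with $M=3n$, multiplication by any of them has norm at most $\sqrt{6n}$.

Call the pair $t$ *strong* if $|\beta_t|>\alpha_t$, and *weak* otherwise. For weak pairs put $\lambda_t=\beta_t/\alpha_t$, and define

$$
\Omega=\sum_{t\text{ weak}}\lambda_t\,w_t\tilde w_t,\qquad S=\sum_{t\text{ weak}}|\lambda_t|^2 .
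$$

The forms $w_t\tilde w_t$ commute and square to zero. Therefore

$$
\Gamma(\Phi)=u_1\cdots u_s\prod_{t\text{ strong}}(\alpha_t+\beta_tw_t\tilde w_t)\ \Big(\prod_{t\text{ weak}}\alpha_t\Big)\sum_{l\ge0}\frac{\Omega^l}{l!}. \tag{9}
$$

*Strong pairs.* Suppose there are $h$ strong pairs. Each has $\alpha_t\le2^{-1/2}$. In the expansion of their product, the coefficients of the terms that contain exactly $j$ pairs have total absolute value at most

$$
\binom hj2^{-(h-j)/2}\le(1-2^{-1/2})^{-j}\le4^j ,
$$

because a binomial probability is at most one. Multiplication by the sum of these terms thus has norm at most $(24n)^j$.

*Weak pairs.* The modes are orthonormal and $\Gamma$ is a contraction on one-particle vectors, so $\sum_t\lambda_t\,w_t\otimes\tilde w_t$ has norm at most $\sqrt S$. The product map $\Lambda^3\otimes\Lambda^3\to\Lambda^6$ has norm $\sqrt{20}$, since each basis 6-form arises from $\binom63=20$ ordered pairs of basis 3-forms. By Lemma 2,

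$$
\|L_\Omega\|\le\sqrt{18n^3\cdot20S}\le19\,n^{3/2}\sqrt S .
$$

Since $|\lambda_t|\le1$, we have

$$
\prod_{t\text{ weak}}\alpha_t=\prod_{t\text{ weak}}(1+|\lambda_t|^2)^{-1/2}\le e^{-S/4}.
$$

Using $S^le^{-S/2}\le2^l\,l!$ and $n^l/l!\le e^n$, we obtain

$$
\Big(\prod_{t\text{ weak}}\alpha_t\Big)\frac{\|L_\Omega\|^l}{l!}\le\frac{(27\,n^{3/2})^l}{\sqrt{l!}}\le(27n)^l\,e^{n/2}.
$$

*Conclusion.* The top component of (9) is the sum of the terms with $s+2j+2l=n$. There are at most $\lfloor n/2\rfloor+1\le2^{n/2}$ such pairs $(j,l)$. Each contributes a vector of norm at most

$$
(6n)^{s/2}(24n)^j(27n)^l\,e^{n/2}\le(27en)^{n/2}.
$$

Thus $\|\Gamma(\Phi)_{3n}\|^2\le(54en)^n$. Combining this with (8) and $n!\ge(n/e)^n$ gives

$$
|\langle\Psi_n,\Phi\rangle|^2\le(54e^3/n)^n\le(1085/n)^n .
$$

∎

### Proofs of Theorem 3 and Corollary 1

Take $n=\big\lfloor\log r/(6.5\sqrt{\log\log r})\big\rfloor$, so that $\log n=(1+o(1))\log\log r$. For large $r$ we have $n^3\le r$ and

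$$
\log R_n^2=(6+o(1))\,n\sqrt{\log n}\le\log r .
$$

Also, for large $r$,

$$
n\log(n/1085)=\frac{1+o(1)}{6.5}\,\log r\,\sqrt{\log\log r}\ \ge\ \frac17\log r\,\sqrt{\log\log r}. \tag{10}
$$

Let $\Psi=\Psi_n$ on $N=r$ modes. Theorems 1 and 2 give the bounds on its rank and fidelity, and (2) gives the bound on the extent. This proves Theorem 3.

For Corollary 1, take $T=\det_n$, whose rank is at most $R_n\le r$. Hadamard's inequality gives $\|T\|_\sigma=1$, and $\|T\|_F^2=n!$. Duality of the two norms gives $\|T\|_F^2\le\|T\|_*\|T\|_\sigma$. Since $n!\ge(n/1085)^n$, the claim follows from (10). ∎
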